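\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Remark}{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}
\title{Polynomial-Time Codes with an Order-Optimal Gap to Capacity for the AWGN Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast codes with polynomial-time encoding and decoding can approach the capacity of the additive white Gaussian noise (AWGN) channel. Using polar codes of length $n$, Fong and Tan obtained a gap to capacity of $O(n^{-1/4.714}\log n)$ with polynomially small error probability. On discrete memoryless channels, polar codes with large kernels attain a gap of $n^{-1/2+\alpha}$ for every fixed $\alpha>0$. We construct polynomial-time codes with polynomially small error probability and gap $O(\sqrt{(\log n)/n})$. At this error probability, no code of any complexity is better by more than a constant factor. The result holds for the AWGN channel and for every memoryless channel with a finite input alphabet. The codes are not polar codes. They rest on two ideas: (i) a power allocation that matches two state evolution curves exactly; (ii) a decoder that follows a curve of fixed points of approximate message passing, which we analyze by the Kac--Rice formula.

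In the moderate deviations regime, the same codes attain error probability $\varepsilon$ with the order-optimal gap $O(\sqrt{\log(1/\varepsilon)/n})$, using polynomially many decoding steps on average.
\end{abstract}

\section{Introduction}
\subsection{The Additive White Gaussian Noise Channel}
The AWGN channel has outputs $Y_i=X_i+Z_i$, $1\le i\le n$, where the $Z_i$ are independent standard normal variables and every codeword obeys $\sum_iX_i^2\le nP$. Its capacity is $\mathrm C(P)=\frac12\ln(1+P)$ nats. Suppose that the error probability $\varepsilon$ tends to zero and $\ln(1/\varepsilon)=o(n)$. Then the smallest gap to capacity over all codes is
\begin{equation}
(1+o(1))\sqrt{\frac{2\mathrm V(P)\ln(1/\varepsilon)}{n}}, \label{converse}
\end{equation}
where $\mathrm V(P)>0$ is the dispersion \cite{PV10}. The same law holds for discrete memoryless channels of positive dispersion \cite{PV10,AW14}. The codes used to prove \eqref{converse} have no known efficient decoder.

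\subsection{The Gap to Capacity of Efficient Codes}
A family of codes has scaling exponent $\mu$ if its gap is $n^{-1/\mu+o(1)}$ at a given error probability. For Ar\i kan's polar codes \cite{Arikan} on binary-input symmetric channels, $\mu\le4.714$ was proved in \cite{MHU} and $\mu\le4.63$ in \cite{WLVG}. The standard analysis of these codes cannot give less than $3.579$ \cite{HAU}. Fong and Tan \cite[Th.~1]{FT} carried the bound $4.714$ over to the AWGN channel, with gap $O(n^{-1/4.714}\log n)$ and error probability $O(n^{-3}\log n)$.

Large kernels give $\mu\le2+\alpha$ for every fixed $\alpha>0$. This was shown for erasure channels by Fazeli et al.\ \cite{FHMV}, and for binary-input symmetric channels by Guruswami, Riazanov and Ye \cite{GRY}. Wang and Duursma \cite{WD} obtained gap $n^{-\rho}$ and error probability $\exp(-n^\pi)$ on all discrete memoryless channels whenever $\pi+2\rho<1$. Beyond erasure channels, these are the best guarantees for polynomial-time codes that we know of. They miss \eqref{converse} by a power of $n$, and the kernel size in \cite{GRY} is at least exponential in $1/\alpha$.

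In this paper we attain \eqref{converse} up to a constant factor (Theorems~\ref{thm1} and~\ref{thm2}). The price is that our running time is a polynomial of large degree, whereas that of polar codes is quasi-linear.

Several ingredients come from earlier work. Gaussian matrices with a power allocation are the basis of sparse superposition codes \cite{JB,RGV}. Curve matching is the design principle of \cite{Luby,LLMP}, and dithered periodic measurements appear in \cite{Bouf}. Our decoding equations modify the fixed-point equations of generalized approximate message passing \cite{Rangan}. Fixed points of this kind have been studied through the Kac--Rice formula and planted models \cite{FMM,Huang}, and those of belief propagation through homotopy \cite{Knoll}. Following a solution curve through its turning points goes back to \cite{CMY}. Bounding the cost by an expected condition length comes from work on polynomial systems \cite{Shub,BP}.

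\subsection{Paper Outline}
Section~\ref{sec:back} collects known results. Section~\ref{sec:enc} constructs the encoder, and Section~\ref{sec:dec} constructs and analyzes the decoder. Section~\ref{sec:main} proves the main result, Section~\ref{sec:md} treats moderate deviations, and Section~\ref{sec:end} lists what remains open. Three technical lemmas are proved in the appendices.

\subsection{Notation}
Information is measured in nats. We write $Z$ for an independent standard normal variable, $\ee$ for Euler's number, and $s_{\min}$ for the smallest singular value. We fix $\nu\in(0,1)$ and a reliability parameter $\Lambda$ with
\[
\ln n\le\Lambda\le n^{1-\nu}.
\]
Three large constants $L$, $K_1$ and $K$ will be chosen, in this order, and $n$ is large in terms of all of them. Constants $C$, and those implied by $O(\cdot)$, $\lesssim$ and $\asymp$, may depend on the channel, $\nu$ and $L$. They do not depend on $K_1$ or $K$. The notation $\tO(\cdot)$ hides powers of $\ln n$, and \emph{negligible} means $n^{-\omega(1)}$.

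\section{Background: Codes and Existing Results}\label{sec:back}
\subsection{Codes}
\begin{Definition}
An \emph{$(n,k,\varepsilon)$-code} sends $k$ uniform bits in $n$ channel uses with average error probability at most $\varepsilon$. Its rate is $(k\ln2)/n$. On the AWGN channel, every codeword must obey the power constraint.
\end{Definition}

Running time counts bit operations. The encoder and decoder store a description of the code. The decoder can read the likelihood ratios of each channel output to any precision, at a cost polynomial in the number of bits.

\subsection{Existing Results}
\begin{Lemma}[{\cite{WV}}]\label{lem:quad}
Let $X$ follow the $M$-point Gauss quadrature of $\mathcal N(0,P)$. Then $\mathrm C(P)-I(X;X+Z)\le4(1+P)(P/(1+P))^{2M}$. By the quadrature remainder formula, the even moments of $X$ are at most those of $\mathcal N(0,P)$.
\end{Lemma}

\begin{Lemma}[{Kac--Rice formula \cite[Ch.~6]{AzW}, see also \cite{AAL}}]\label{lem:KR}
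Let $F$ be a random map from an open subset of $\R^{D+1}$ to $\R^D$. Suppose that $F$ is affine in a finite-dimensional Gaussian vector, with $C^2$ coefficients, and that each $F(z)$ has a density $p_{F(z)}$. Then almost surely $F'$ has full rank at every zero. For every Borel set $\mathcal B$, the arc-length integral
\[
W(\mathcal B)\triangleq\int_{\mathcal B\cap F^{-1}(0)}\frac{|\dd z|}{s_{\min}(F'(z))}
\quad\text{satisfies}\quad
\E W(\mathcal B)\le\int_{\mathcal B}\E[\Pi(z)\mid F(z)=0]\,p_{F(z)}(0)\,\dd z,
\]
where $\Pi(z)$ is the product of the $D-1$ largest singular values of $F'(z)$.
\end{Lemma}

\begin{Lemma}[{path following, cf.\ \cite{Shub}}]\label{lem:path}
Let $\mathcal B$ be a compact arc of zeros of $F$ on which $F'$ has full rank. Suppose $\|F'\|,\|F''\|\le\Gamma$ within distance $1/\Gamma$ of $\mathcal B$, where $\Gamma\ge1$. Starting at one end, the arc can be traced to accuracy $1/\Gamma$ in $O(1+\Gamma^2W(\mathcal B))$ Newton steps.
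\end{Lemma}
\begin{IEEEproof}
Consider a zero with smallest singular value $s$, and a small absolute constant $c$. On the ball of radius $cs/\Gamma^2$ around it, $F'$ varies by at most $cs$. The zeros in this ball therefore form one nearly straight arc. A tangent step followed by $O(1)$ Newton corrections advances along it by a fixed fraction of the radius.
\end{IEEEproof}

We use Bernstein's inequality in the following form. If the $X_i$ are independent and $\sum_i\E|X_i|^l\le l!\,\sigma^2b^{l-2}$ for all $l\ge2$, then $|\sum_i(X_i-\E X_i)|\lesssim\sigma\sqrt x+bx$ with probability at least $1-2\ee^{-x}$.

Let $\mmse(s)$ be the minimum mean squared error for a uniform sign $X$ observed as $\sqrt sX+Z$. It is standard (see \cite{GSV}) that $\int_0^\infty\mmse(s)\,\dd s=2\ln2$, that $\mmse'(s)=-\E\sech^4(s+\sqrt sZ)$, and that $\mmse(s)=\ee^{-s/2}\E\sech(\sqrt sZ)$. Inserting the Fourier transform of $\sech$ gives
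\begin{equation}
\mmse(s)=\int_0^\infty\sech(\pi x/2)\,\ee^{-(1+x^2)s/2}\,\dd x. \label{mmse}
\end{equation}
In particular, $\mmse$ and each of its derivatives are $O(\ee^{-s/2})$.

\section{Construction of the Encoder}\label{sec:enc}
\subsection{Admissible Channels}
Let $q(y|x)$ be a channel and let $f$ be a $1$-periodic step function from $\R$ to its input alphabet. Let $U$ be uniform on $\R/\mathbb Z$, let $Y$ be the output for the input $f(U)$, and put $U_v\triangleq U-\sqrt vZ\bmod1$.

\begin{Definition}
The pair $(q,f)$ is \emph{admissible}, with constant $C_0$, if the following hold.
\begin{enumerate}
\item[(A1)] $f$ has at most $(\ln n)^2$ jumps per period, and $q(y|x)\le n^2q(y|x')$ for all values $x,x'$ of $f$.
\item[(A2)] $I_0\triangleq I(U;Y)\ge1/C_0$, and $I(U;Y|U_v)\le C_0v^{1/4}$ for all $v>0$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:adm}
Consider a fixed finite-input channel of positive capacity, or the AWGN channel with power $P'\in[P/2,P]$. After random processing of the output, it admits an admissible $f$ with $C_0$ independent of $n$ and with $I_0$ within $O(\ln n/n)$ of capacity. In the AWGN case, $f(U)$ is a Gauss quadrature of $\mathcal N(0,P')$.
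\end{Lemma}
\begin{IEEEproof}
For a finite-input channel, let $f(U)$ have a capacity-achieving law. Then $\Pr\{f(U)\ne f(U_v)\}\lesssim\sqrt v$, so Fano's inequality gives $I(U;Y|U_v)\le H(f(U)|U_v)\lesssim v^{1/4}$.

For the AWGN channel, use Lemma~\ref{lem:quad} with $M=\lfloor(\ln n)^2\rfloor$, and take $f$ nondecreasing on $[0,1)$. Truncating $f$ at $\pm b$ leaves total variation at most $4b$ per period. Since $\E f(U)^4\le3P^2$, we get $\E(f(U+h)-f(U))^2\lesssim b^2|h|+b^{-2}$. With $b=|h|^{-1/4}$, this yields $I(U;Y|U_v)\le\frac12\E(f(U)-f(U_v))^2\lesssim v^{1/4}$.

Finally, with probability $1/n$, replace each output by an independent output for a uniformly chosen value of $f$. This enforces (A1), does not increase $I(U;Y|U_v)$, and lowers $I_0$ by $O(\ln n/n)$.
\end{IEEEproof}

Until Section~\ref{sec:main} we fix an admissible pair. Constants depend on it only through $C_0$.

\subsection{Exact Curve Matching}
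Let $J(v)$ be the Fisher information of the conditional density of $U_v$ given $Y$, averaged over $Y$. Let $T>0$ be a random period such that $\ln T^2$ has density $\varpi(x)\triangleq\sech(x/L)/(\pi L)$. Define
\[
g(v)\triangleq n\,\E\big[T^{-2}J(v/T^2)\big],\qquad N_1(x)\triangleq\ee^xg(\ee^x).
\]
Informally, a decoder whose estimate has total squared error $v$ can see each coordinate of the message in noise of variance $1/g(v)$. The next lemma gives a distribution of powers for which this noise level leads back to squared error exactly $v$, for every $v$. It is proved in Appendix~\ref{app:match}.

\begin{Lemma}\label{lem:match}
For a sufficiently large constant $L\ge100/\nu$, the following hold.
\begin{enumerate}
\item[(a)] $N_1(x)\asymp n\ee^{-|x|/L}$, $\;-vg'(v)/g(v)\in[\frac12,\frac32]$, and $v^2|g''(v)|\lesssim g(v)$.
\item[(b)] Let $v_*(\tau)\triangleq g^{-1}(1/\tau)$ and $N_2(y)\triangleq\ee^{-y}v_*(\ee^y)$, so that $N_2(x-\ln N_1(x))=N_1(x)$. Then $|N_2'/N_2|\le3/L$ and $\int\sqrt{N_2}\lesssim\sqrt n$.
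\item[(c)] There is a positive function $u\asymp N_2$ such that $\int u=nI_0/\ln2$ and
\[
v_*(\tau)=\int u(y)\,\ee^y\mmse(\ee^y/\tau)\,\dd y\qquad\text{for all }\tau>0.
\]
\end{enumerate}
\end{Lemma}

\subsection{The Code}
Let $[y_-,y_+]$ be the image of $\{|x|\le\frac L2\ln(n/\Lambda)\}$ under $x\mapsto x-\ln N_1(x)$. Put
\[
t_\pm\triangleq y_\pm\pm2\ln n,\qquad\delta(t)\triangleq\sqrt{\Lambda/N_2(t)}.
\]
By Lemma~\ref{lem:match}, $N_2\gtrsim\sqrt{n\Lambda}$ on $[y_-,y_+]$, and $N_2$ has integral $O(\sqrt{n\Lambda})$ outside this interval. Also $|t_\pm|\lesssim\ln n$, and $n^{-1/2}\lesssim\delta\le n^{-\nu/8}$ on $[t_--2,t_++2]$.

Consider the measure with density $u(1-C_1K\delta)$ on $[y_-,y_+]$, where the constant $C_1$ is chosen below. Let $k$ be the integer part of its mass, and let $y_j$ be the point where its distribution function equals $j$. The powers are $p_j\triangleq\ee^{y_j}$, $1\le j\le k$. Since $\int u\delta\lesssim\sqrt{n\Lambda}$, we have
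\begin{equation}
k\ln2\ge nI_0-O(K\sqrt{n\Lambda}). \label{rate}
\end{equation}

\begin{Definition}\label{def:enc}
Let $A\in\R^{n\times k}$ have standard normal entries, let the $T_i$ be copies of $T$, and let the $\Delta_i$ be uniform on $[0,1]$, all independent. The message selects the signs of $\beta_j=\pm\sqrt{p_j}$. The codeword is
\[
X_i=f(U_i),\qquad U_i\triangleq\Delta_i+(A\beta)_i/T_i\bmod1.
\]
\end{Definition}

Because of the dithers $\Delta_i$, the triples $(T_i,U_i,Y_i)$ are i.i.d.\ and independent of $(A,\beta)$.

For $t\in[t_--1,t_++1]$, define the following functions of $t$:
\begin{gather*}
\tau\triangleq\ee^t,\quad N\triangleq N_2(t),\quad\gamma\triangleq\delta^{3/5},\quad s_j\triangleq p_j/\tau,\quad m(\tau)\triangleq\sum_jp_j\mmse(s_j),\\
v\triangleq(1-2K\delta)v_*(\tau),\quad\kappa\triangleq|g'(v)|/g(v)^2,\quad G\triangleq(1-\gamma)^2\kappa\,m'(\tau).
\end{gather*}
We abbreviate $g=g(v)$ and $m=m(\tau)$. Note that $v\asymp N\tau$, $g\asymp1/\tau$ and $\kappa\asymp1/N$.

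If $h$ vanishes at infinity, then $\sum_jh(y_j)$ differs from the integral of $h$ against the above measure by at most the total variation of $h$. Lemma~\ref{lem:match} and \eqref{mmse} therefore give
\begin{equation}
\sum_j\min(s_j,s_j^{-1})\lesssim N,\qquad m'\le v_*'+O(1),\qquad|m''|\lesssim N/\tau. \label{sums}
\end{equation}
The mass removed from $u$ on $[t-1,t+1]$ is at least a constant times $C_1K\delta N$. So we can choose $C_1$ such that $m\le(1-3K\delta)v_*$. Next, differentiating $1/g(v_*)=\tau$ and using Lemma~\ref{lem:match}(a) gives $\kappa v_*'=1+O(K\delta)$. Altogether,
\begin{equation}
v-m\ge K\delta v_*,\qquad1+K\delta\le\tau g\le1+4K\delta,\qquad0\le G\le1-\gamma. \label{slack}
\end{equation}

\section{Construction and Analysis of the Decoder}\label{sec:dec}
\subsection{The Decoding Equations}
Let $S\triangleq(\ln n)^2$. Choose monotone $C^3$ splines $\theta$ and $\chi$, with polynomially bounded derivatives, as follows. We require $\theta=0$ on $[0,n^{-2}]$, $\theta(s)=s$ on $[2n^{-2},S]$, and $\theta(s)\le\min(s,2S)$. We require $\chi=1$ on $[0,S]$ and $\chi=0$ on $[2S,\infty)$. Define
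\begin{align*}
\eta_j(r)&\triangleq(1-\gamma\chi(s_j))\sqrt{p_j}\tanh\big(\theta(s_j)r/\sqrt{p_j}\big),\\
\ell_i(\omega)&\triangleq\ln\E_Z\,q\big(Y_i\,\big|\,f(\Delta_i+(\omega+\sqrt vZ)/T_i)\big).
\end{align*}
For $\omega\in\R^n$ and $r\in\R^k$, put
\[
B\triangleq-\sum_i\ell_i''(\omega_i),\quad\rho_i\triangleq\frac{\ell_i'(\omega_i)}B,\quad a\triangleq\sum_j\eta_j'(r_j),\quad\sigma_1\triangleq\sqrt{v-m},\quad\sigma_2\triangleq\sqrt{\tau-\|\rho\|^2}.
\]

\begin{Definition}\label{def:dec}
Let $\zeta\in\R^n$ and $\xi\in\R^k$ be independent standard normal vectors. The decoder considers the equations
\begin{equation}
\omega=A\eta(r)-a\rho-\sigma_1\zeta,\qquad r=\eta(r)+A^{\mathsf T}\rho+\sigma_2\xi \label{TAP}
\end{equation}
in the unknowns $(\omega,r,t)$. At $t=t_+$ we have $\eta\equiv0$, so there is at most one solution, and it is explicit. The decoder follows the solution curve from this point by Lemma~\ref{lem:path}, starting in the direction of decreasing $t$. When $t\le t_-$, it outputs the signs of $\eta(r)$. It declares an error if a step is undefined or if a time limit, specified below, is exceeded.
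\end{Definition}

\begin{Remark}
Up to cutoffs, $\eta_j$ is the posterior mean multiplied by $1-\gamma$. This shrinkage creates the stability margin $1-G\ge\gamma$. It increases the squared error only by a relative amount $\tO(\gamma^2)=o(\delta)$, because the posterior mean minimizes that error. Hence the margin costs nothing in the order of the gap.
\end{Remark}

\subsection{A Region That Traps the Curve}
Let $\mathcal D$ consist of $\beta$ and the triples $(T_i,U_i,Y_i)$. It is independent of $(A,\zeta,\xi)$. For the analysis we translate the unknowns to $e\triangleq A\beta-\omega$ and $w\triangleq r-\beta$, and we put
\[
\psi_i(e)\triangleq-\partial_e\ln\E_Z\,q\big(Y_i\,\big|\,f(U_i+(\sqrt vZ-e)/T_i)\big),\qquad\phi_j(w)\triangleq\eta_j(\beta_j+w)-\beta_j.
\]
These functions are determined by $\mathcal D$ and $t$, and we apply them to vectors coordinatewise. We have $B=\sum_i\psi_i'(e_i)$ and $\rho=\psi(e)/B$. With $z=(e,w,t)$, equations \eqref{TAP} become
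\[
F(z)\triangleq\big(e-a\rho+A\phi-\sigma_1\zeta,\;\;w-\phi-A^{\mathsf T}\rho-\sigma_2\xi\big)=0.
\]
Let $\Psi\triangleq\diag(\psi_i'(e_i))/B$ and $\Phi\triangleq\diag(\phi_j'(w_j))$, so that $\tr\Psi=1$ and $\tr\Phi=a$. Define
\[
V\triangleq\|\phi\|^2+\sigma_1^2,\qquad
\hat\alpha_1\triangleq\frac{\langle\rho,e\rangle-V}{V+\|\rho\|^2/\kappa},\qquad
\hat\alpha_2\triangleq\frac{\langle\phi,w\rangle-\tau a}{\|\phi\|^2+\tau/\kappa}.
\]
For $\alpha\in\R^2$, let $\mathcal E(\alpha)\triangleq[(\alpha_1+\alpha_2)^2+(1-G)\alpha_2^2]/\kappa$. By \eqref{slack}, $\|\alpha\|^2\le3\kappa\mathcal E(\alpha)/\gamma$. Since $\kappa\Lambda\asymp\delta^2$, we have
\begin{equation}
\mathcal E(\alpha)\le3K_1\Lambda\quad\Longrightarrow\quad|\alpha_1+G\alpha_2|\lesssim\sqrt{K_1}\,\delta\ \text{ and }\ \|\alpha\|=\tO(\delta^{0.7}). \label{small}
\end{equation}

\begin{Definition}
For $c\in\{1,2\}$, let $\mathcal R_c$ be the set of $z$ with $t\in(t_--1,t_++1)$ and $\|(e,w)\|<n^{C_2}$ such that
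\begin{enumerate}
\item[(R1)] $\mathcal E(\hat\alpha)<cK_1\Lambda$;
\item[(R2)] $|V/v-1|$, $|B/g-1|$, $|\tr\Psi^2/\kappa-1|$ and $|\kappa\tr\Phi^2-G|$ are less than $c\delta^{2/3}$;
\item[(R3)] $\|\rho\|^2<(1-(3-c)\delta)\tau$.
\end{enumerate}
We take $C_2$ so large that, if $\|A\|,\|\zeta\|,\|\xi\|\le n$, every zero of $F$ satisfying (R2) and (R3) has $\|(e,w)\|\le n^{C_2}/2$.
\end{Definition}

The sets $\mathcal R_1\subset\mathcal R_2$ are open and are determined by $\mathcal D$. We have $0\le\phi_j'\le2S$. By \eqref{derivs} in Appendix~\ref{app:typ}, $|\psi_i'|=\tO(1/v)$ and all derivatives of $\psi_i$ of fixed order are at most $n^C$. These bounds hold everywhere. In particular, the two maps in the next definition are coordinatewise diffeomorphisms.

\begin{Definition}
For $\mathcal E(\alpha)\le3K_1\Lambda$, let $Q_{t,\alpha}$ be the following law of $(e,w)$ given $\mathcal D$. First, $w-\alpha_2\phi(w)\sim\mathcal N(0,\tau I)$. Then, given $w$, $e-\frac{\alpha_1}{\kappa g}\psi(e)\sim\mathcal N(0,VI)$. We use the same symbol for its density.
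\end{Definition}

The next two lemmas bound the Kac--Rice integrand by these densities.

\begin{Lemma}\label{lem:dens}
For $z\in\mathcal R_2$, put $\tilde\alpha=(\hat\alpha_1g/B,\hat\alpha_2)$. Then $\mathcal E(\tilde\alpha)\le\frac52K_1\Lambda$ and, given $\mathcal D$,
\[
p_{F(z)}(0)\le\delta^{-1/2}\exp\big(a-\mathcal E(\hat\alpha)/4\big)\,Q_{t,\tilde\alpha}(e,w).
\]
\end{Lemma}
\begin{IEEEproof}
The first claim holds because $\|\tilde\alpha-\hat\alpha\|=o(\delta)$. The vector $(-A\phi+\sigma_1\zeta,\,A^{\mathsf T}\rho+\sigma_2\xi)$ has covariance
\[
\Sigma=\begin{bmatrix}VI&-\rho\phi^{\mathsf T}\\-\phi\rho^{\mathsf T}&\tau I\end{bmatrix},\qquad\det\Sigma=V^n\tau^k\Big(1-\frac{\|\rho\|^2\|\phi\|^2}{V\tau}\Big)\ge\delta V^n\tau^k.
\]
We need its density at $x=(e-a\rho,w-\phi)$. Write $\alpha=\hat\alpha$, $\bar e=e-(\alpha_1/\kappa)\rho$ and $\bar w=w-\alpha_2\phi$. The definition of $\hat\alpha$ says that
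\[
\langle\rho,\bar e\rangle/V=1+\alpha_1,\qquad\langle\phi,\bar w\rangle/\tau=a+\alpha_2/\kappa.
\]
Apply $-\frac12x^{\mathsf T}\Sigma^{-1}x\le\frac12y^{\mathsf T}\Sigma y-\langle x,y\rangle$ with $y=(\bar e/V,\bar w/\tau)$. This gives
\begin{align*}
&-\tfrac12x^{\mathsf T}\Sigma^{-1}x+\frac{\|\bar e\|^2}{2V}+\frac{\|\bar w\|^2}{2\tau}\\
&\quad\le-(1+\alpha_1)\Big(a+\frac{\alpha_2}\kappa\Big)+\Big(a-\frac{\alpha_1}\kappa\Big)(1+\alpha_1)+(1-\alpha_2)\Big(a+\frac{\alpha_2}\kappa\Big)\\
&\quad=a-\frac{\alpha_1}\kappa-a\alpha_2-\frac{\alpha_1^2+\alpha_1\alpha_2+\alpha_2^2}\kappa.
\end{align*}
The density $Q_{t,\tilde\alpha}(e,w)$ is the Gaussian density of $(\bar e,\bar w)$ times $\det(I-\alpha_1\Psi/\kappa)\det(I-\alpha_2\Phi)$. The entries of $\alpha_1\Psi/\kappa$ and $\alpha_2\Phi$ are $\tO(\delta^{0.7})$. By (R2), the logarithm of this product of determinants is
\[
-\frac{\alpha_1}\kappa-a\alpha_2-\frac{\alpha_1^2+G\alpha_2^2+O(\delta^{2/3})\|\alpha\|^2}{2\kappa}.
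\]
Subtracting it leaves $a-\frac12\mathcal E(\alpha)+O(\delta^{2/3}/\gamma)\mathcal E(\alpha)$, and $\delta^{2/3}/\gamma\to0$.
\end{IEEEproof}

\begin{Lemma}\label{lem:det}
For $z\in\mathcal R_2$, we have $\E[\Pi(z)\mid\mathcal D,F(z)=0]\le n^C\ee^{-a}$.
\end{Lemma}

\begin{Lemma}\label{lem:typ}
Let $K$ be sufficiently large in terms of $K_1$, and let $\mathcal E(\alpha)\le3K_1\Lambda$. Draw $\mathcal D$, and then draw $(e,w)$ from $Q_{t,\alpha}$. With probability $1-O(\ee^{-K_1\Lambda})$, conditions (R2) and (R3) hold with $c=1$.
\end{Lemma}

Lemmas~\ref{lem:det} and~\ref{lem:typ} are proved in Appendices~\ref{app:det} and~\ref{app:typ}.

\subsection{Error Probability and Running Time}
\begin{Proposition}\label{prop:main}
For an admissible pair, the random code of Definitions~\ref{def:enc} and~\ref{def:dec} satisfies \eqref{rate} and has error probability at most $\ee^{-2\Lambda}$. The decoder takes at most $n^C$ Newton steps on average, and never more than $n^C\ee^{3\Lambda}$. Encoding takes time $n^C$, and decoding takes time at most $\ee^{C\Lambda}$.
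\end{Proposition}
\begin{IEEEproof}
\emph{Step 1: The condition length.} Let $\mathcal B\subseteq\mathcal R_2$ be determined by $\mathcal D$. Apply Lemma~\ref{lem:KR} given $\mathcal D$, and insert Lemmas~\ref{lem:dens} and~\ref{lem:det}. The factors $\ee^{a}$ and $\ee^{-a}$ cancel. On $\mathcal R_2$, the function $\ln Q_{t,\alpha}(e,w)$ is $n^C$-Lipschitz in $\alpha$. At the cost of a factor $2$, we may therefore round $\tilde\alpha$ to a grid of polynomial size. Summing over the grid, integrating over $t$ and averaging over $\mathcal D$ gives
\[
\E W(\mathcal B)\le n^C\sup_{t,\;\mathcal E(\alpha)\le3K_1\Lambda}\E_{\mathcal D}\E_{Q_{t,\alpha}}\big[\mathbf 1\{z\in\mathcal B\}\,\ee^{-\mathcal E(\hat\alpha)/4}\big].
\]
A point of $\mathcal R_2\setminus\mathcal R_1$ either has $\mathcal E(\hat\alpha)\ge K_1\Lambda$ or lies in the exceptional event of Lemma~\ref{lem:typ}. Hence
\begin{equation}
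\E W(\mathcal R_2)\le n^C,\qquad\E W(\mathcal R_2\setminus\mathcal R_1)\le n^C\ee^{-K_1\Lambda/4}. \label{length}
\end{equation}

\emph{Step 2: The starting point.} At $t=t_+$ we have $\phi=-\beta$ and $a=0$, so the solution is
\[
e=A\beta+\sigma_1\zeta,\qquad w=-\beta+A^{\mathsf T}\rho+\sigma_2\xi.
\]
Here $e\sim\mathcal N(0,VI)$, as under $Q_{t_+,0}$, and (R2) and (R3) do not involve $w$. Lemma~\ref{lem:typ} thus covers these two conditions.

For (R1), put $X=\langle\rho,e\rangle/V-1=B^{-1}\sum_i(\psi_ie_i/V-\psi_i')$. By Gaussian integration by parts, the summands have mean zero and total variance $\sum_i\E[\psi_i^2/V+\psi_i'^2]$. This is $O(N/v^2)$ by \eqref{rowmoments} in Appendix~\ref{app:typ}. Each summand is $\tO((1+|e_i|/\sqrt v)/v)$. Bernstein's inequality and (R2) give $|\hat\alpha_1|\le|X|\lesssim\delta$, except with probability $O(\ee^{-4\Lambda})$.

Given $e$ and $\mathcal D$, the variable $\langle\phi,w\rangle=\|\beta\|^2-\langle A\beta,\rho\rangle-\sigma_2\langle\beta,\xi\rangle$ is normal. Its mean is $-\|\beta\|^2X$ and its variance is at most $\|\beta\|^2\tau$. So $|\hat\alpha_2|\le|X|+\sqrt\kappa|Z|\lesssim\delta$, with a similar exceptional probability. Thus $\mathcal E(\hat\alpha)\lesssim\Lambda$. For large $K_1$, the starting point lies in $\mathcal R_1$ with probability $1-O(\ee^{-4\Lambda})$.

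\emph{Step 3: The curve reaches $t_-$.} Except with probability $\ee^{-4\Lambda}$, we have $\|A\|,\|\zeta\|,\|\xi\|\le n$. Then $F$ meets the derivative bounds of Lemma~\ref{lem:path} near $\mathcal R_2$, with $\Gamma=n^C$. The quantities in (R1)--(R3) have gradients at most $n^C$, and their thresholds for $c=1$ and $c=2$ differ by at least $n^{-C}$. An arc of zeros from $\mathcal R_1$ to a point where one of these conditions fails with $c=2$ therefore forces $W(\mathcal R_2\setminus\mathcal R_1)\ge n^{-C}$. By \eqref{length} and $\Lambda\ge\ln n$, this has probability at most $\ee^{-4\Lambda}$ for large $K_1$. We now fix $K_1$, and then $K$.

Almost surely, the zeros in $\mathcal R_2$ form a one-dimensional manifold of finite length. At the starting point, $\partial F/\partial(e,w)$ is block triangular with identity diagonal blocks. So the curve crosses $t=t_+$ transversally. It cannot return to $t=t_+$, since there is no other zero there. It cannot end in the interior of $\mathcal R_2$, and by the choice of $C_2$ it stays away from $\|(e,w)\|=n^{C_2}$. Outside the exceptional events, it must therefore reach $t=t_--\frac12$ within $\mathcal R_2$.

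For $t\le t_-+\frac12$, condition (R2) gives
\[
\|\eta(r)-\beta\|^2\le V\lesssim N\tau\lesssim\min_jp_j/n.
\]
Hence all output signs are correct.

\emph{Step 4: Cost.} Outside exceptional events of total probability $O(\ee^{-4\Lambda})$, the decoder needs at most $n^C(1+W(\mathcal R_2))$ steps. Set the time limit to $H=n^C\ee^{3\Lambda}$ steps. By \eqref{length} and Markov's inequality, this adds at most $\ee^{-3\Lambda}$ to the error probability. The average number of steps, including the exceptional events, is at most $n^C$.

It remains to account for finite precision. Except with probability $\ee^{-4\Lambda}$, all $|\ln T_i|$ are $O(\Lambda)$ and all $U_i$ are at distance at least $\ee^{-C\Lambda}$ from the jumps of $f$. So $O(\Lambda)$ bits suffice for encoding. In the decoder, $s_{\min}(F')$ starts above $n^{-C}$ and changes by a bounded factor per step, so $O(H)$ bits suffice. The function $\exp(\ell_i)$ is computed from a series of Gaussian integrals if $T_i\ge\sqrt v$, and from its Fourier series otherwise. Both series converge faster than geometrically, and (A1) controls the relative error. The three scalar functions $v,\sigma_1,\gamma$ of $t$ can be stored as $C^2$ splines of polynomial size and relative error $n^{-2}$, which affects none of the estimates. The decoding time is thus polynomial in $H$.
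\end{IEEEproof}

\section{Scaling Exponent and Main Result}\label{sec:main}
\begin{Definition}
Fix $\varepsilon\in(0,1/2)$. A sequence of $(n,k_n,\varepsilon)$-codes for the AWGN channel, with rates $R_n$, has \emph{scaling exponent} $\limsup_{n\to\infty}\,(-\ln n)/\ln|\mathrm C(P)-R_n|$.
\end{Definition}

Every such sequence has scaling exponent at least $2$ \cite[Th.~54]{PPV}. The following theorem is our main result.

\begin{Theorem}\label{thm1}
Fix $P>0$ and $b>0$. There are constants $K^*$ and $D^*$ such that, for all large $n$, the AWGN channel has an $(n,k,n^{-b})$-code with
\begin{equation}
\frac{k\ln2}n\ge\mathrm C(P)-K^*\sqrt{\frac{\ln n}n} \label{main}
\end{equation}
whose encoder and decoder are deterministic and run in worst-case time $n^{D^*}$. In particular, these codes have scaling exponent $2$. The bound \eqref{main}, with the corresponding capacity, is also attained in polynomial time on every memoryless channel with a finite input alphabet.
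\end{Theorem}
\begin{IEEEproof}
We argue for a general $\Lambda$. Put $P'=P(1-C\sqrt{\Lambda/n})$, and apply Lemma~\ref{lem:adm} and Proposition~\ref{prop:main}. The rate is at least $\mathrm C(P)-O(K\sqrt{\Lambda/n})$.

The symbols $X_i$ are i.i.d., and their even moments are at most those of $\mathcal N(0,P')$. For large $C$, Bernstein's inequality gives $\Pr\{\sum_iX_i^2>nP\}\le\ee^{-3\Lambda}$. In that event the encoder sends the zero word, and, as in \cite{FT}, we count the outage as an error. The error probability is now at most $2\ee^{-2\Lambda}$, and the average number of steps is still polynomial.

By Markov's inequality, we can fix $A$, the periods, the dithers, $\zeta$, $\xi$ and the randomness of Lemma~\ref{lem:adm} so that both quantities are at most three times their averages. This gives a deterministic $(n,k,\ee^{-\Lambda})$-code. For a finite-input channel of positive capacity, omit the power adjustment; zero capacity is trivial. Finally, take $\nu=1/2$ and $\Lambda=\max(b,1)\ln n$, so that $\ee^{C\Lambda}$ is polynomial in $n$.
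\end{IEEEproof}

\begin{Remark}
By \eqref{converse}, every code with error probability $n^{-b}$ has gap at least $(1-o(1))\sqrt{2b\mathrm V(P)\ln n/n}$. So \eqref{main} is optimal up to the value of $K^*$. With $b=3$, Theorem~\ref{thm1} meets the error probability of \cite[Th.~1]{FT} and replaces its gap by one of the best possible order.
\end{Remark}

\section{Moderate Deviations Regime}\label{sec:md}
\begin{Theorem}\label{thm2}
Fix $P>0$ and $\nu\in(0,1)$. There are constants $K^*$ and $D^*$ such that, for all large $n$ and all $\varepsilon\in[\exp(-n^{1-\nu}),1/n]$, the AWGN channel has an $(n,k,\varepsilon)$-code with
\[
\frac{k\ln2}n\ge\mathrm C(P)-K^*\sqrt{\frac{\ln(1/\varepsilon)}n}.
\]
Encoding takes time $n^{D^*}$. Decoding takes at most $n^{D^*}$ Newton steps on average, and time at most $(n/\varepsilon)^{D^*}$ in the worst case. The same holds for every memoryless channel with a finite input alphabet.
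\end{Theorem}
\begin{IEEEproof}
Take $\Lambda=\ln(1/\varepsilon)$ in the proof of Theorem~\ref{thm1}.
\end{IEEEproof}

\begin{Remark}
For $\varepsilon=\exp(-n^\pi)$ with $0<\pi<1$, the gap is $O(n^{-(1-\pi)/2})$. This lies on the boundary of the open region attained in \cite{WD}, although our complexity guarantee is weaker than theirs.
\end{Remark}

\section{Concluding Remarks}\label{sec:end}
At polynomially small error probability, requiring polynomial time costs only a constant factor in the gap to capacity. Three questions remain open. First, for fixed $\varepsilon<1/2$ the optimal gap is $\Theta(n^{-1/2})$, and our bound exceeds it by a factor $\sqrt{\ln n}$. This factor comes from the term $n^C$ in \eqref{length}. Second, we do not obtain the sharp constant in \eqref{converse}. Third, our codes are drawn at random and $D^*$ is large. We do not know whether explicit codes with quasi-linear complexity can attain \eqref{main}.

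\appendices
\section{Proof of Lemma~\ref{lem:match}}\label{app:match}
\emph{Parts (a) and (b).} Put $h_1(x)=\ee^xJ(\ee^x)$, so that $N_1=n\,\varpi*h_1$. De Bruijn's identity gives $\frac{\dd}{\dd v}I(U_v;Y)=-J(v)/2$. Hence $\int h_1=2I_0$, and
\[
\int_{-\infty}^xh_1=2I(U;Y|U_{\ee^x})\le2C_0\ee^{x/4},\qquad\int_x^\infty h_1\le2I(U;U_{\ee^x})\lesssim\ee^{-x}\quad(x\ge0).
\]
The last bound holds because the wrapped normal law of variance $v$ has $\chi^2$-divergence $2\sum_{l\ge1}\ee^{-4\pi^2l^2v}$ from the uniform law. For $L\ge8$, these tail bounds and (A2) give $N_1(x)\asymp n\ee^{-|x|/L}$.

In the rest of this proof, the constants in $O(1/L)$ are absolute. On the strip $|\im x|\le4$ we have $|\varpi'/\varpi|=|\tanh(x/L)|/L\le1/L$. Since $h_1\ge0$, the function $N_1$ is analytic there, with
\[
N_1(x)=N_1(\re x)(1+O(1/L)),\qquad|N_1'/N_1|\le2/L.
\]
Together with Cauchy's estimate for $N_1''$, this proves (a).

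For $|\im y|\le3$, the map $x\mapsto y+\ln N_1(x)$ is a contraction of that strip. Its fixed point $x(y)$ is analytic in $y$, with $x'=1+O(1/L)$. So $N_2(y)=N_1(x(y))$ is analytic on $|\im y|\le3$ and satisfies $|N_2'/N_2|\le3/L$ there. Changing variables gives $\int\sqrt{N_2}\lesssim\sqrt n$ and $\int N_2=\int(N_1-N_1')=2nI_0$.

\emph{Part (c).} Put $h_2(x)=\ee^x\mmse(\ee^x)$ and write $\hat h(z)=\int h(x)\ee^{zx}\dd x$. We must solve
\begin{equation}
\int h_2(x)u(y+x)\,\dd x=N_2(y). \label{deconv}
\end{equation}
By \eqref{mmse} and the substitution $s=\ln(1+x^2)$,
\[
\hat h_2(z)=2^{1+z}\Gamma(1+z)\int_0^\infty\ee^{-zs}\,\frac{\sech(\pi x/2)}{2x}\,\dd s,\qquad x=\sqrt{\ee^s-1}.
\]
We claim that this has no zero with $|\re z|\le1/2$. For real $z$ the integral is positive. Otherwise let $b=|\im z|$. The function $R(s)=(1+x^2)^{-\re z}\sech(\pi x/2)/(2x)$ is strictly decreasing, so the imaginary part of the integral has absolute value
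\[
\int_0^\infty R(s)\sin(bs)\,\dd s\ge\int_0^{\pi/b}\big(R(s)-R(s+\pi/b)\big)\sin(bs)\,\dd s>0.
\]
This proves the claim. Since $R(s)\sim1/(2\sqrt s)$ as $s\to0$, the lower bound is of order $b^{-1/2}$ for large $b$. By Stirling's formula, $|1/\hat h_2(z)|\lesssim(1+|z|)^C\ee^{\pi|z|/2}$ on this strip.

Because $2>\pi/2$, the function $1/(\hat h_2(z)\cos2z)$ is analytic and decays exponentially on $|\re z|\le1/2$. It therefore equals $\hat h_0(z)$ for a fixed real function $h_0$ with $|h_0(x)|\lesssim\ee^{-|x|/2}$. Define
\[
u(y)\triangleq\int h_0(x)\,\re N_2(y+x+2\ii)\,\dd x.
\]
Averaging the shifts by $\pm2\ii$ multiplies $\ee^{zy}$ by $\cos2z$. Since $N_2$ decays exponentially in its strip, taking Fourier transforms proves \eqref{deconv}. The bound on $N_2'/N_2$ gives
\[
u(y)/N_2(y)=\hat h_0(0)+O(1/L)=1/(2\ln2)+O(1/L).
\]
So $u$ is positive and $u\asymp N_2$ for large $L$. Integrating \eqref{deconv} gives $\int u=nI_0/\ln2$.

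\section{Proof of Lemma~\ref{lem:det}}\label{app:det}
\emph{Reduction to a determinant.} The value $F(z)$ depends on $A$ only through $A\phi$ and $A^{\mathsf T}\rho$. Resampling these components of $A$ gives a standard normal matrix $\tilde A$, independent of $F(z)$, such that $A-\tilde A$ has rank at most $2$. Put
\[
\Theta=\diag(\Psi,\Phi),\qquad\Omega=\begin{bmatrix}-aI&\tilde A\\-\tilde A^{\mathsf T}&-I\end{bmatrix},\qquad E=\diag(I_n,-I_k),\qquad M=I+\Omega\Theta.
\]
Then $F'(z)-[M\;\;0]$ has rank at most $8$. Indeed, the resampling contributes $4$, the gradients of $B$, $a$ and $\sigma_2$ contribute $3$, and the column of $t$ contributes $1$.

Let $M_*=M+\ii E\Theta/n$. Since $\Theta EM$ is symmetric, $\|M_*x\|^2=\|Mx\|^2+\|\Theta x\|^2/n^2$ for every complex vector $x$. Thus the singular values of $M_*$ dominate those of $M$. Also $x=Mx-\Omega\Theta x$ gives $s_{\min}(M_*)\ge(1+n\|\Omega\|)^{-1}$. By Weyl's inequalities,
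\[
\Pi(z)\le\|F'(z)\|^8\,(1+n\|\Omega\|)^9\,|\det M_*|.
\]
Given $F(z)=0$, the Gaussian vector $(A,\zeta,\xi)$ has covariance at most the identity. Its mean has norm $(x^{\mathsf T}\Sigma^{-1}x)^{1/2}\le n^C$, with $x$ and $\Sigma$ as in the proof of Lemma~\ref{lem:dens}. So the first two factors have polynomially bounded moments. By the Cauchy--Schwarz inequality, it suffices to prove
\begin{equation}
\E|\det M_*|^2\lesssim\gamma^{-6}\ee^{-2a}. \label{second}
\end{equation}

\emph{Proof of \eqref{second}.} We use the standard duality for characteristic polynomials (cf.\ \cite{BH}). In this proof, $\Psi_i$ and $\Phi_j$ denote diagonal entries. The diagonal blocks of $M_*$ are $I-a_1\Psi$ and $I-b_1\Phi$, where $a_1=a-\ii/n$ and $b_1=1+\ii/n$. Let $a_2,b_2$ be their conjugates. Since $\det(I+X\Theta)=\det(I+\Theta^{1/2}X\Theta^{1/2})$, we can write $|\det M_*|^2$ as the Berezin integral of the exponential of
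\begin{align*}
&\sum_i\big[(1-a_1\Psi_i)x_{i1}x_{i2}+(1-a_2\Psi_i)x_{i3}x_{i4}\big]+\sum_j\big[(1-b_1\Phi_j)y_{j2}y_{j1}+(1-b_2\Phi_j)y_{j4}y_{j3}\big]\\
&\qquad+\sum_{i,j}\tilde A_{ij}\sqrt{\Psi_i}\sqrt{\Phi_j}\sum_{l=1}^4x_{il}y_{jl},
\end{align*}
where the $x_{il}$ and $y_{jl}$ anticommute. Averaging over $\tilde A$ replaces the last sum by
\[
\sum_{l<l'}X_{ll'}Y_{ll'},\qquad X_{ll'}=\sum_i\Psi_ix_{il}x_{il'},\quad Y_{ll'}=\sum_j\Phi_jy_{jl'}y_{jl}.
\]
Let $z=(z_{ll'})_{l<l'}$ now denote six independent standard complex normal variables, and put $c=\sqrt\kappa$. We decouple each product by $\exp(XY)=\E\exp(zX/c+c\bar zY)$. The Berezin integral then factors into $4\times4$ Pfaffians, one for each $i$ and each $j$. We remove $a_1,b_1,a_2,b_2$ from these Pfaffians by the identity
\[
\E\,h(z-s,\bar z-s')=\ee^{-ss'}\,\E\big[h(z,\bar z)\,\ee^{-s'z-s\bar z}\big],
\]
valid for polynomials $h$, applied to $z_{12}$ and $z_{34}$. The result is
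\[
\E|\det M_*|^2=\ee^{-a_1b_1-a_2b_2}\,\E\Big[\ee^{-(b_1z_{12}+b_2z_{34})/c-c(a_1\bar z_{12}+a_2\bar z_{34})}\prod_iP_z(\Psi_i/c)\prod_jP_{\bar z}(c\Phi_j)\Big],
\]
where $P_z(s)=1+s(z_{12}+z_{34})+s^2(z_{12}z_{34}-z_{13}z_{24}+z_{14}z_{23})$.

The square of $P_z(s)$ is the determinant of an antisymmetric $4\times4$ matrix. Its entries above the diagonal are $sz_{ll'}$, with $1$ added in positions $12$ and $34$. Every $4\times4$ matrix $X$ satisfies $|\det X|\le\exp((\|X\|_{\mathrm F}^2-4)/2)$. Hence, for real $s$,
\[
|P_z(s)|\le\exp\big(s\re(z_{12}+z_{34})+s^2\|z\|^2/2\big).
\]
Since $\tr\Psi=1$ and $\tr\Phi=a$, the linear terms in the exponents cancel up to $O(n^{-1/2}\|z\|)$. By (R2) and \eqref{slack}, $\frac12(\tr\Psi^2/\kappa+\kappa\tr\Phi^2)\le1-\gamma/3$. Therefore
\[
\E|\det M_*|^2\le\ee^{-2a}\,\E\exp\big((1-\gamma/3)\|z\|^2+O(n^{-1/2}\|z\|)\big)\lesssim\gamma^{-6}\ee^{-2a}.
\]

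\section{Proof of Lemma~\ref{lem:typ}}\label{app:typ}
We use \eqref{small} throughout, and we apply Bernstein's inequality with $x=K_1\Lambda$.

\subsection{The Message Coordinates}
Put $\bar w=w-\alpha_2\phi(w)$, $Z_j=\bar w_j/\sqrt\tau$ and $\bar r=\beta+\bar w/(1-\alpha_2)$. Then $\bar r$ is an observation of $\beta$ in Gaussian noise of variance $\bar\tau=\tau/(1-\alpha_2)^2$. Moreover $r-\alpha_2\eta(r)=(1-\alpha_2)\bar r$, so $\eta(r)$ is a function of $\bar r$. The posterior mean given $\bar r$ is $\bar\eta_j=\sqrt{p_j}\tanh(\sqrt{p_j}\,\bar r_j/\bar\tau)$. By orthogonality,
\begin{equation}
\E\|\phi\|^2=m(\bar\tau)+\E\|\eta-\bar\eta\|^2. \label{pyth}
\end{equation}

If $s_j\le S$, the arguments of $\tanh$ in $\eta_j$ and $\bar\eta_j$ differ by $\tO((|\alpha_2|+1/n)(1+|Z_j|))$. So $\E(\eta_j-\bar\eta_j)^2=\tO(\gamma^2)p_j$.

For any $j$, the event $|Z_j|\le\sqrt{s_j}/4$ implies $|w_j|\le\sqrt{p_j}/2$, and hence
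\begin{equation}
|\phi_j|\le\sqrt{p_j}\big(\gamma\chi(s_j)+2\ee^{-\theta(s_j)}\big),\qquad\phi_j'\le4\theta(s_j)\ee^{-\theta(s_j)}. \label{good}
\end{equation}
The complementary event has probability at most $2\ee^{-s_j/32}$, and $|\phi_j|\le2\sqrt{p_j}$ always holds. For $s_j>S$, it follows that $\E(\eta_j-\bar\eta_j)^2$ is $O(\gamma^2\chi(s_j)p_j)$ plus a negligible term. By \eqref{sums}, $\sum_{s_j\le2S}p_j=\tO(v)$. The last term of \eqref{pyth} is thus $\tO(\gamma^2)v=o(\delta)v$.

The same bounds, with $s_j\le n^C$, give $\E(\phi_j^2/\tau)^l\le C^ll!\min(s_j,s_j^{-1})$ for all $l\ge2$. Expanding $m(\bar\tau)$ and applying \eqref{sums} and Bernstein's inequality, we obtain
\begin{equation}
V-v=\|\phi\|^2-m=2\alpha_2\tau m'+O(\sqrt{K_1}\,\delta v). \label{Vest}
\end{equation}
In particular, $V/v-1=\tO(\delta^{0.7})$.

For $2n^{-2}\le s_j\le S$, we have $\phi_j'=(1-\gamma)s_j\sech^2(\pm s_j+\sqrt{s_j}Z_j+O(|\alpha_2|s_j))$. Therefore
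\[
\E\phi_j'^2=(1-\gamma)^2s_j^2|\mmse'(s_j)|+O(|\alpha_2|s_j^3).
\]
By \eqref{good}, \eqref{mmse} and $\phi_j'\le s_j$, the other indices contribute $o(1)$ both to $\E\tr\Phi^2$ and to $m'=\sum_js_j^2|\mmse'(s_j)|$. Since $\phi_j'\le2S$, Bernstein's inequality gives $\kappa\tr\Phi^2=G+\tO(\delta^{0.7})$.

\subsection{The Channel Coordinates}
Fix $w$ satisfying \eqref{Vest}. Put $\mu=\alpha_1/(\kappa g)$, so that $|\mu|\lesssim|\alpha_1|v$ and $\bar e=e-\mu\psi(e)\sim\mathcal N(0,VI)$. The $n$ coordinates are now i.i.d., and we drop the index $i$.

\emph{Derivative bounds.} Derivatives of $\psi$ in $e$ and $v$ are, up to powers of $v$, polynomials in the moments of $Z$ weighted by the likelihood $q(Y|f(U+(\sqrt vZ-e)/T))$. By (A1), the weighted law has density at most $n^2$ with respect to the normal law. Hence, for fixed $l,l'\ge0$ and all $e$ and $v$,
\begin{equation}
|\partial_e^l\partial_v^{l'}\psi|=\tO\big(v^{-(l+1)/2-l'}\big). \label{derivs}
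\end{equation}

Call a coordinate \emph{active} if $T\ge\sqrt v/\ln n$ and $f(\cdot/T)$ has a jump within $4\sqrt v\ln n$ of $TU$. For an inactive coordinate, the left side of \eqref{derivs} is negligible when $|e|\le2\sqrt v\ln n$ and the variance lies in $[v/2,2v]$. If $T<\sqrt v/\ln n$, this follows from the Fourier series of the smoothed likelihood. Otherwise it follows from the Gaussian tail bound. The probability of being active is at most
\[
\int_{\ln v-2\ln\ln n}^\infty\varpi(x)\,8(\ln n)^3\ee^{(\ln v-x)/2}\,\dd x=\tO(\varpi(\ln v))=\tO(N/n).
\]
Also $|e-\bar e|=\tO(\delta^{0.7}\sqrt v)$, and $|\bar e|>\sqrt v\ln n$ has negligible probability. So when we bound a sum of expectations by \eqref{derivs}, only $\tO(N)$ terms count.

\emph{Comparison with the score.} Let $\bar\psi$ be the function $\psi$ with variance $V$ in place of $v$, evaluated at $\bar e$. It is the score of the observation $TU-\bar e\bmod T$ given $(Y,T)$. Let $h$ be a smooth bounded function of this observation and of $(Y,T)$. Integration by parts gives
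\begin{equation}
\E[\partial h/\partial\bar e]=\E[h\bar\psi]. \label{stein}
\end{equation}
Taking $h=\bar\psi$ gives $n\E\bar\psi'=n\E\bar\psi^2=g(V)$. Taking $h=\bar\psi^3$ and using the Cauchy--Schwarz inequality gives $\E\bar\psi^4\le9\E\bar\psi'^2$. The derivative of Fisher information along the heat flow gives $n\E\bar\psi'^2=|g'(V)|$.

By \eqref{derivs}, $\psi(e)-\bar\psi=\tO(\delta^{0.7}/\sqrt v)$ and $\psi'(e)-\bar\psi'=\tO(\delta^{0.7}/v)$. Consequently,
\begin{equation}
n\E\psi^2,\ n\E\psi'=g\,(1+\tO(\delta^{0.7})),\qquad n\E\psi'^2=\kappa g^2(1+\tO(\delta^{0.7})),\qquad n\E\psi^4\lesssim N/v^2. \label{rowmoments}
\end{equation}
Bernstein's inequality now shows that $B/g$ and $\tr\Psi^2/\kappa$ are $1+\tO(\delta^{0.7})$. Since $0.7>2/3$, this completes (R2).

\emph{Condition (R3).} The value $\psi(e)$ is also a function of the same observation and of $(Y,T)$, and its derivative in $\bar e$ is $\psi'/(1-\mu\psi')$. By \eqref{stein},
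\[
n\E\Big[\frac{2\psi'}{1-\mu\psi'}-\psi^2\Big]=g(V)-n\E(\psi-\bar\psi)^2=g(V)+o(\delta)g.
\]
We expand the fraction and use $n\mu\E\psi'^2=\alpha_1g+o(\delta)g$. We then expand $g(V)$ by Lemma~\ref{lem:match}(a) and insert \eqref{Vest}, noting that $\kappa m'\tau g=G+O(\gamma)$. This gives
\begin{align*}
\E\big[2B-\|\psi\|^2\big]&=g\big[1-\kappa g(V-v)-2\alpha_1+o(\delta)\big]\\
&=g\big[1-2(\alpha_1+G\alpha_2)+O(\sqrt{K_1}\,\delta)\big]=g\big[1+O(\sqrt{K_1}\,\delta)\big],
\end{align*}
where the last step is \eqref{small}. The summands $2\psi'-\psi^2$ are $\tO(1/v)$, and by \eqref{rowmoments} their total variance is $O(N/v^2)$. Their sum therefore deviates from its mean by $O(\sqrt{K_1}\,\delta g)$. Finally, by \eqref{slack},
\[
\frac1{\|\rho\|^2}=\frac{B^2}{\|\psi\|^2}\ge2B-\|\psi\|^2\ge\frac{(1+K\delta)(1-C\sqrt{K_1}\,\delta)}\tau.
\]
For $K\ge C\sqrt{K_1}+3$, this proves (R3) with $c=1$.

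\end{document}
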